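\documentclass[11pt]{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate,hyperref}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Og}{\mathcal{O}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\Ga}{\mathbf{G}_{\mathrm a}}
\newcommand{\Gm}{\mathbf{G}_{\mathrm m}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\bH}{\overline{\mathscr{H}}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
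\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}

\title{Group schemes and tame ramification\\ over imperfect residue fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $\Og_K$ be a complete discrete valuation ring whose residue field is separably closed of characteristic $p>0$, but not necessarily perfect. We describe the smoothenings, over all tame extensions of $K$, of an arbitrary flat separated $\Og_K$-group scheme of finite type with smooth generic fibre. No commutativity is assumed. The jumps of such a group scheme are rational, and so is its motivic zeta function. We deduce the same for the Néron lft-models of all commutative wound groups and all wound unipotent groups, and we determine the pole of the zeta function and its order. This removes the hypotheses on both the group and the residue field from the rationality theorems of Overkamp and Vanni. Their bound on the denominators of the jumps does not extend: over imperfect residue fields, every rational number in $[0,1)$ is a jump of a torus split by an elementary Abelian $p$-extension of ramification index one.
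\end{abstract}

\tableofcontents

\section{Introduction}
Throughout, $K$ is a complete discretely valued field with valuation ring $\Og_K$. Its residue field $k$ is separably closed of characteristic $p>0$, and \emph{may be imperfect}. For $d$ prime to $p$, we write $K(d)$ for the extension of $K$ of degree $d$. A smooth algebraic $K$-group $G$ is \emph{wound} if it receives no non-trivial homomorphism from $\Ga$. If $G$ is connected, commutative and wound, then $G(d):=G\times_KK(d)$ has a Néron lft-model $\sG(d)$ over $\Og_{K(d)}$ \cite[Chapter 10]{BLR}.

Two invariants record how this model varies with $d$. The elementary divisors $j_{1,d}\le\dots\le j_{g,d}$ of the inclusion
$$\Lie\sG(1)\otimes_{\Og_K}\Og_{K(d)}\subseteq\Lie\sG(d)$$
are the \emph{$d$-jumps} of $G$, and their sum is denoted by $\ord_G(d)$. As $d$ becomes more divisible, the quotients $j_{i,d}/d$ converge to real numbers $j_i$. These are the \emph{jumps} of Edixhoven's filtration \cite{Edi}; their sum is the tame base change conductor $c_{\mathrm{tame}}(G)$. The second invariant is the \emph{motivic zeta function} of Halle and Nicaise \cite{HNII},
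$$Z_G(x):=\sum_{p\nmid d}[\sG(d)_k^{\mathrm{qc}}]\,\LL^{\ord_G(d)}x^d\in K_0(\mathrm{Var}_k)[\![x]\!].$$
Here $\LL=[\mathbf A^1_k]$, and $\sG(d)_k^{\mathrm{qc}}$ is the union of the components of finite order.

Edixhoven asked whether the jumps are rational, and Halle and Nicaise whether $Z_G(x)$ is. Affirmative answers have been given for
\begin{enumerate}
\item tamely ramified semiabelian varieties \cite{Edi,HNII,HN},
\item Jacobians of smooth curves of index one \cite{Halle,HN,EHN} and of certain singular curves \cite{Ov}, and
\item commutative unirational wound groups, and Abelian varieties with potentially totally multiplicative reduction, by Overkamp and Vanni \cite[Theorems A and B]{OV}.
\end{enumerate}
In the last two cases, $k$ is assumed to be algebraically closed. For imperfect $k$, the results of \cite[Section 8]{OV} concern only jumps. They cover tori which are direct factors of rational varieties, and one family of unipotent groups.

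We shall obtain rationality in general from a theorem about arbitrary group schemes. Recall that a group scheme of finite type over a discrete valuation ring, with smooth generic fibre, has a \emph{group smoothening} \cite[7.1, Theorem 5]{BLR}. This is a smooth model of the generic fibre with the same points in smooth schemes.

\begin{mainthm}[Theorems \ref{thm:structure} and \ref{thm:zetaA}]\label{A}
Let $\sG$ be a flat separated group scheme of finite type over $\Og_K$ whose generic fibre is smooth of dimension $g$. Let $\sH(d)$ be the group smoothening of $\sG\times_{\Og_K}\Og_{K(d)}$. There exist $j_1,\dots,j_g\in\Q\cap[0,1)$ and an integer $\delta$ prime to $p$ such that, for every $d$ prime to $p$,
\begin{enumerate}[(i)]
\item the elementary divisors of $\Lie\sH(1)\otimes\Og_{K(d)}\subseteq\Lie\sH(d)$ are $\lfloor dj_1\rfloor,\dots,\lfloor dj_g\rfloor$, and
\item $[\sH(d)_k]=[\sH(\gcd(d,\delta))_k]$ in $K_0(\mathrm{Var}_k)$.
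\end{enumerate}
In particular, the motivic zeta function formed from the $\sH(d)$ is rational.
\end{mainthm}

The group scheme need not be commutative, connected or affine. For instance, it may be the orthogonal group of any quadratic lattice in residue characteristic $2$, as long as its generic fibre is smooth. For Néron lft-models we deduce the following.

\begin{mainthm}[Theorem \ref{thm:zetaB}]\label{B}
Let $G$ be a smooth connected wound algebraic group over $K$ which is commutative or unipotent. Then the jumps $j_i$ of $G$ are rational, its $d$-jumps are the integers $\lfloor dj_i\rfloor$, and $Z_G(x)$ is a rational function. Moreover, $Z_G(\LL^{-s})$ has a unique pole, at $s=c_{\mathrm{tame}}(G)$, of order $1+\max_d\tau(d)$.
\end{mainthm}

The integer $\tau(d)$ is defined in Subsection \ref{sec:wound}. It vanishes for affine $G$. If $G$ is an Abelian variety and $k$ is algebraically closed, it is the toric rank of $G(d)$, so the pole is the one found in \cite{HN} for tame Abelian varieties and Jacobians.

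Overkamp and Vanni also bound denominators. Let $T$ be a torus split by $L$, and let $j$ be a jump of $T$. They show that $[L:K]j\in\Z$ if $k$ is algebraically closed. For the tori they treat over imperfect $k$, they show that $e_{L/K}\,j\in\Z$, where $e_{L/K}$ is the ramification index. Our method gives no such bound, and the next result shows that none exists in general.

\begin{mainthm}[Theorem \ref{thm:tori}]\label{C}
For every prime $p$ and every $j\in\Q\cap[0,1)$, there exist a field $K$ as above, of characteristic $p$, and a $K$-torus which has $j$ as a jump and is split by an elementary Abelian $p$-extension of ramification index one.
\end{mainthm}

Two cases remain open. The residue fields in Theorem \ref{C} have large finite $p$-rank, and we do not know what happens when $[k:k^p]=p$. Also, for a group which is neither commutative nor unipotent, our results apply to its Néron models only when all its tame points lie in one integral structure (Definition \ref{def:int}).

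\section{Background}
We normalise the valuation $v$ on an algebraic closure of $K$ by $v(\pi)=1$, where $\pi$ is a uniformiser of $K$. The degrees $d$, $dm$, $\delta$ of tame extensions are always prime to $p$. We put $K^t:=\bigcup_dK(d)$ and $I_d:=\Gal(K^t/K(d))$. The value group of $K^t$ is $\Z_{(p)}$.

\subsection{Integral structures}
The following notion lets us treat smoothenings and Néron models together.

\begin{definition}\label{def:int}
An \emph{integral structure} on a smooth algebraic $K$-group $G$ consists of a finite Galois extension $L/K$ and a smooth separated $\Og_L$-group scheme $\sM$ of finite type with generic fibre $G_L$, such that the semilinear action of $\Gamma:=\Gal(L/K)$ on $G_L$ extends to $\sM$.
\end{definition}

Given an integral structure, put $L(d):=LK(d)$ and $H(d):=G(K(d))\cap\sM(\Og_{L(d)})$. Let $\sH(d)$ be the group smoothening of the closure of $G(d)$ in $\Res_{\Og_{L(d)}/\Og_{K(d)}}\sM_{\Og_{L(d)}}$. Then $\sH(d)(\Og_{K(d)})=H(d)$, and we have the following mapping property.
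\begin{itemize}
\item[(MP)] Let $Z$ be a smooth $\Og_{K(d)}$-scheme, or $Z=\Spec\Og_{K(d)}[\![T_1,\dots,T_n]\!]$. A morphism from the generic fibre of $Z$ to $G(d)$ extends to $\sH(d)$ if and only if its base change to $L(d)$ extends to $\sM$.
\end{itemize}
The case of power series follows from the smooth case by Popescu's theorem \cite[Tag 07GC]{Stacks}.

\begin{lemma}\label{lem:int}
Let $G\to G_1$ be a finite surjective homomorphism of smooth algebraic $K$-groups. Let $L_0/K$ be finite Galois, and let $\sG_1$ be a flat separated $\Og_{L_0}$-group scheme of finite type which is a Galois-stable model of $G_{1,L_0}$. For a sufficiently large finite Galois extension $L/K$, the normalisation $\sM$ of $\sG_{1,\Og_L}$ in $G_L$ is an integral structure. If $G=G_1$ and $L_0=K$, then $\sH(d)$ is the group smoothening of $\sG_{1,\Og_{K(d)}}$.
\end{lemma}
\begin{proof}
By the reduced fibre theorem \cite{BLRIV}, $\sM$ has geometrically reduced special fibre for a suitable separable $L$. Its formation then commutes with further extensions, so we may take $L$ Galois. The product $\sM\times\sM$ is flat with smooth generic fibre and reduced special fibre, hence normal. So the group law extends to $\sM$, as do the inverse and the Galois action. A flat group scheme with geometrically reduced fibres is smooth.

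For the last claim, let $Z$ be smooth over $\Og_{K(d)}$. By descent, a morphism on its generic fibre extends to $\sG_1$ if and only if it does so over $\Og_{L(d)}$. Since $Z_{\Og_{L(d)}}$ is normal, this happens if and only if it extends to $\sM$.
\end{proof}

\subsection{Edixhoven's filtration}
For Néron lft-models, the definitions in the introduction agree with those in terms of Edixhoven's filtration; see \cite[Propositions 2.3 and 2.6]{OV}. We only need the first step of this filtration. The argument is Edixhoven's \cite[\S\S3--5]{Edi}.

\begin{proposition}\label{prop:edi}
Let $\mu_m=\Gal(K(dm)/K(d))$. The map $\sH(d)_k\to(\sH(dm)_k)^{\mu_m}$ is smooth and surjective, with split unipotent kernel.
\end{proposition}
\begin{proof}
The scheme $(\Res_{\Og_{K(dm)}/\Og_{K(d)}}\sH(dm))^{\mu_m}$ is smooth \cite[Proposition 3.4]{Edi} and satisfies (MP) for smooth $Z$, so it equals $\sH(d)$. Filter the special fibre of the Weil restriction by the powers of the maximal ideal of $\Og_{K(dm)}$. The top quotient is $\sH(dm)_k$, and the other graded pieces are vector groups with linear $\mu_m$-action. As $m$ is invertible in $k$, taking invariants preserves these extensions.
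\end{proof}

These kernels are smooth and connected, and they increase with $m$. So they stabilise to a split unipotent group $U(d)$. Put $\bH(d):=\sH(d)_k/U(d)$. Then $\bH(d)=(\sH(dm)_k)^{\mu_m}$ for all sufficiently divisible $m$. It follows that, for all $d$ and $m$,
\begin{equation}\label{eq:fix}
\bH(d)=\bH(dm)^{\mu_m}.
\end{equation}
Torsors under $U(d)$ are Zariski-locally trivial. Hence, with $u=\dim G-\dim\bH(d)$,
\begin{equation}\label{eq:class}
[\sH(d)_k]=\LL^u[\bH(d)]\qquad\text{and}\qquad[\sH(d)^0_k]=\LL^u[\bH(d)^0].
\end{equation}

\subsection{Outline of the proof}
In \cite{OV}, a torus is written as a quotient of an induced torus, and the map on Néron lft-models is shown to be flat. This rests on a vanishing theorem in Galois cohomology which fails for imperfect $k$. We shall instead view $G$ as a \emph{subgroup} of $\Res_{L/K}G_L$.
\begin{enumerate}
\item The Weil restriction of the formal group of $\sM$ is an open polydisc $B$ over $K$ with rational radii. It carries an action of $\Gamma$ whose fixed locus is $B\cap G$.
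\item We impose $\Gamma$-invariance to increasing precision $\eta$, shrinking the polydisc as $\eta$ grows. The group law provides coordinates in which the equations have leading part $\sum a_iT_i^{q_i}$, where the $q_i$ are powers of $p$ and no cancellation occurs at tame points.
\item The coordinates must be changed repeatedly, but the tuple $(q_i)$ never increases lexicographically. While it is constant, $\eta$ advances in steps of fixed size. So after finitely many steps the implicit function theorem applies, and yields a polydisc $P\subseteq G$.
\item The radii of $P$ give the jumps. Tame inertia acts through a finite quotient on the integral points modulo $P$, which gives the periodicity of the special fibres.
\end{enumerate}
The normalisation of leading terms is modelled on the treatment of additive polynomials by Tits \cite[Appendix B]{CGP} and by van den Dries and Kuhlmann \cite{DK}. Alternating it with changes of weights resembles Hironaka's preparation of characteristic polyhedra \cite{Hir}. The polydisc $P$ plays the role which \cite{EHN} anticipates for a logarithmic Néron model.

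\section{Polydiscs}
Let $\sigma\in\Q^m$. The \emph{level} of $x\in(K^t)^m$ is $w_\sigma(x):=\min_s(v(x_s)-\sigma_s)$. We write $D_\sigma$ for the open polydisc $\{w_\sigma>0\}$ and call the $\sigma_s$ its \emph{radii}. The function $w_\sigma$ is a norm, written additively, on the tangent space of $D_\sigma$ at $0$. Since $K$ is complete and discretely valued, finite-dimensional normed $K$-vector spaces have orthogonal bases, and their subspaces have orthogonal complements.

Let $f=\sum_Ja_JT^J$ with $a_J\in K(d)^m$. Its \emph{level} on $D_\rho$ is $\inf_J(w_\sigma(a_J)+J\cdot\rho)$. We call $f$ a \emph{tame map} $D_\rho\to D_\sigma$ if $f(0)=0$ and its level is $\ge0$. We call it a \emph{map} if moreover it is defined over $K$. A \emph{polydisc group} is a polydisc $D$ with a formal group law, not necessarily commutative, which is a map $D\times D\to D$.

\begin{lemma}\label{lem:disc}
\begin{enumerate}[(i)]
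\item If $f$ has level $>-\infty$, then its level is the infimum of $w_\sigma(f(x))$ over $x\in D_\rho(K^t)$.
\item A map is an isomorphism if and only if its linear part is a bijective isometry.
\item In a polydisc group, inversion is a map, and $x\mapsto x^n$ is an automorphism of the polydisc for $n$ prime to $p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $\rho'>\rho$ have entries in $\Z_{(p)}$. Only finitely many monomials of $f$ have minimal level for the radii $\rho'$. As $k$ is infinite, this level is attained at some $x$ with $v(x_i)=\rho_i'$. Now let $\rho'\to\rho$.

(ii) After a finite extension and a rescaling, all radii are $0$, and this is the formal inverse function theorem. The formal inverse is defined over $K$.

(iii) Apply (ii) to $(x,y)\mapsto(x,xy)$ and to $x\mapsto x^n$.
\end{proof}

Let $\widetilde K=k[t^{\pm1}]$ and $\widetilde K^t=k[t^r:r\in\Z_{(p)}]$ be the graded rings of $K$ and $K^t$ for the valuation. A non-zero $a\in K^m$ has a \emph{leading form} $\tilde a$ in the graded module $\widetilde K^m$ of $(K^m,w_\sigma)$. If $f$ has level $\ge\eta$, its \emph{reduction at level $\eta$} is
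$$\tilde f:=\sum_{w_\sigma(a_J)+J\cdot\rho=\eta}\tilde a_JT^J.$$
The levels of the monomials lie in a discrete set, so $\tilde f=0$ if and only if $f$ has level $>\eta$. If $h$ is a map into $D_\rho$ with reduction $\tilde h$ at level $0$, then $f\circ h$ has reduction $\tilde f\circ\tilde h$. The \emph{order} of a series always means its $T$-adic order.

\begin{definition}
A finite family $(\tilde a_i,q_i)$ of leading forms $\tilde a_i\in\widetilde K^m$ and powers $q_i\ge1$ of $p$ is \emph{anisotropic} if $\sum_i\tilde a_ib_i^{q_i}=0$ has only the trivial solution with $b_i\in\widetilde K$.
\end{definition}

\begin{lemma}\label{lem:aniso}
For an anisotropic family, this equation also has only the trivial solution in polynomial rings over $\widetilde K$, and in $\widetilde K^t$. In particular, for all $x_i\in K^t$,
$$w_\sigma\Big(\sum_ia_ix_i^{q_i}\Big)=\min_iw_\sigma(a_ix_i^{q_i}).$$
\end{lemma}
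\begin{proof}
For polynomials, compare the coefficients of each monomial. The ring $\widetilde K^t$ is graded by $\Z_{(p)}/\Z$, on which $p$ is invertible. So we may assume that all $b_i^{q_i}$ lie in $t^{q\xi}\widetilde K$, where $q=\max q_i$ and $\xi\in\Z_{(p)}$. Then $b_i=c_it^{\xi q/q_i}$ with $c_i\in\widetilde K$, and $\sum\tilde a_ic_i^{q_i}=0$. Hence all $c_i$ vanish.
\end{proof}

\section{Equalisers}
Let $\alpha,\beta\colon B\to C=D_\sigma$ be homomorphisms of polydisc groups. Put $\psi(x):=\alpha(x)\beta(x)^{-1}$, $w:=w_\sigma$ and $N:=\dim B$. In coordinates, the neutral elements are written as $0$.

\begin{theorem}\label{thm:eq}
Suppose that the germ of $\psi$ at the origin is a submersion followed by an immersion. Then there exist a polydisc group $B_\infty$ and a homomorphism $B_\infty\to B$, injective on tangent spaces and on $K^t$-points, with the following properties.
\begin{enumerate}[(i)]
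\item A tame map $h$ from a polydisc to $B$ factors through $B_\infty$ if and only if $\psi h=0$.
\item For all sufficiently divisible $d$, every continuous cocycle $I_d\to\{x\in B(K^t):\psi(x)=0\}$ takes values in $B_\infty(K^t)$.
\end{enumerate}
\end{theorem}

We have
$$\psi(xy)=\psi(x)\cdot\beta(x)\psi(y)\beta(x)^{-1}=\psi(x)+\psi(y)+\Psi(x,\psi(x),\psi(y)),$$
where $+$ is addition of coordinates and $\Psi(x,a,b)$ is a map $B\times C\times C\to C$. It satisfies $\Psi(x,a,0)=0=\Psi(0,0,b)$. Thus each monomial of $\Psi$ contains a coordinate of $b$, and also a coordinate of $x$ or of $a$. By induction on the number of factors, we obtain three rules.
\begin{itemize}
\item[(R1)] If $x_i\in B(K^t)$ and all $\psi(x_i)$ have level $\ge s$, then $\psi(\prod x_i)-\sum\psi(x_i)$ has level $>s$.
\item[(R2)] Let $x_i$ be maps from a polydisc to $B$ such that the $\psi x_i$ have level $\ge\eta$, with reductions of order $\ge n$. Then $\psi(\prod x_i)$ has level $\ge\eta$. Its reduction is the sum of those of the $\psi x_i$, up to terms of order $>n$.
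\item[(R3)] If in addition $\eta>0$ and the $x_i$ have positive level as maps to $B$, then the reduction is exactly this sum.
\end{itemize}

\subsection{Frames}
\begin{definition}
A \emph{stage} at level $\eta\in\Q_{\ge0}$ is a polydisc group $B_\eta$ with a homomorphism to $B$, bijective on tangent spaces and injective on $K^t$-points, such that
\begin{enumerate}[(i)]
\item a tame map $h$ to $B$ factors through $B_\eta$ if and only if $\psi h$ has level $\ge\eta$, and
\item statement (ii) of Theorem \ref{thm:eq} holds with $B_\eta$ in place of $B_\infty$.
\end{enumerate}
A \emph{frame} of $B_\eta$ is a family of maps $\gamma_i\colon D_{\rho_i}\to B_\eta$ from discs, for $1\le i\le N$, such that $\gamma_1(T_1)\cdots\gamma_N(T_N)$ is an isomorphism $D_\rho\to B_\eta$.
\end{definition}

The group $B$ is a stage at level $0$, and its coordinate axes form a frame. By Lemma \ref{lem:disc}, being a frame depends only on the linear parts of the $\gamma_i$.

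Given a frame, put $f_i:=\psi\gamma_i$ and let $\tilde f_i$ be its reduction at level $\eta$. Call a set $I$ of indices \emph{settled} if each $\tilde f_i$ with $i\in I$ has a lowest term $\tilde a_iT^{q_i}$ with $q_i$ a power of $p$, and the family $(\tilde a_i,q_i)_{i\in I}$ is anisotropic. The frame is \emph{reduced} if there is a settled $I$ with $\tilde f_j=0$ for all $j\notin I$. In that case we put $q_j:=\infty$ for $j\notin I$. The \emph{type} of a reduced frame is the list of all $q_i$ in increasing order. Types are well-ordered lexicographically.

\begin{lemma}\label{lem:step}
Let $I$ be settled. Suppose that $q_i\le n$ for $i\in I$, and that $\tilde f_i$ has order $\ge n$ for $i\notin I$. Let $j\notin I$ be such that $\tilde f_j$ has lowest term $aT^n$. Then one of the following holds.
\begin{enumerate}[(a)]
\item There are $b_i\in K$ such that replacing $\gamma_j$ by
$$\gamma_j(T)\prod_{i\in I,\ q_i\mid n}\gamma_i(b_iT^{n/q_i})$$
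gives a frame with the same radii in which $\tilde f_j$ has order $>n$.
\item The set $I\cup\{j\}$ is settled.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $E$ be the additive group of all sums $\sum_{i\in I,\,q_i\mid n}\tilde a_ic_i^{q_i}$ with $c_i\in\widetilde K$.

Suppose first that $-a$ is such a sum. We may take $c_i$ homogeneous of degree $\rho_i-n\rho_j/q_i$, and we lift it to $b_i\in K$. Then $b_iT^{n/q_i}$ is a map $D_{\rho_j}\to D_{\rho_i}$. The substitution in (a) changes the linear parts by a unipotent isometry, and by (R2) it cancels $aT^n$.

Now suppose that $a\notin E$. We claim that $n$ is a power of $p$. Write
$$\gamma_j(T)\gamma_j(T')=\prod_i\gamma_i(h_i(T,T')).$$
Restricting to the axes shows that $h_j-T-T'$ and the $h_i$ with $i\ne j$ have order $\ge2$. Apply $\psi$ and use (R2) on both sides. If some $\tilde f_i(\tilde h_i)$ with $i\in I$ had order $<n$, the terms of lowest order would cancel, contrary to Lemma \ref{lem:aniso}. Comparing terms of degree $n$ therefore gives
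$$a\big(T^n+T'^n-(T+T')^n\big)=\sum_{i\in I,\ q_i\mid n}\tilde a_iP_i(T,T')^{q_i}$$
for some forms $P_i$ over $\widetilde K$. If $n$ is not a power of $p$, then $\binom nr\in\F_p^\times$ for some $0<r<n$. The coefficient of $T^rT'^{n-r}$ then shows that $a\in E$, a contradiction.

So $n$ is a power of $p$, and every $q_i$ with $i\in I$ divides it. A homogeneous relation $\sum\tilde a_ic_i^{q_i}+ac^n=0$ with $c\ne0$ would give $a\in E$ on dividing by $c^n$. Hence (b) holds.
\end{proof}

\begin{lemma}\label{lem:reduced}
Let $I$ be a settled set, possibly empty. Suppose that $q_i\le n$ for $i\in I$, and that $\tilde f_j$ has order $\ge n$ for $j\notin I$. Then $B_\eta$ has a reduced frame with the same $\gamma_i$ for $i\in I$, in which all other exponents are $\ge n$.
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:step} repeatedly to an index $j\notin I$ for which $\tilde f_j$ has least order, enlarging $I$ in case (b). That case occurs at most $N$ times. If the process does not stop, the least order $n'$ tends to infinity, and $\gamma_j$ is modified only in degrees $\ge n'/\max_{i\in I}q_i$. So the curves converge $T$-adically. The limit is a frame with $\tilde f_j=0$ for $j\notin I$.
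\end{proof}

\subsection{Raising the level}
Fix a reduced frame of $B_\eta$ with settled set $I$. Let $n_0$ be the least common denominator of the $\sigma_s$ and of the $\rho_j$ with $j\notin I$. Put $M:=n_0\cdot(\max_{i\in I}q_i)!$, or $M:=n_0$ if $I$ is empty. Let $\eta'$ be the least element of $\frac1M\Z$ greater than $\eta$, and put
$$\rho_i':=\rho_i+(\eta'-\eta)/q_i.$$
In particular, $\rho_j'=\rho_j$ for $j\notin I$. We identify $B_\eta$ with $D_\rho$ by means of the frame.

\begin{proposition}\label{prop:flow}
The polydisc $B_{\eta'}:=D_{\rho'}$ is a stage at level $\eta'$.
\end{proposition}
\begin{proof}
Write $f_i=\sum_na_{i,n}T^n$. For $i\in I$, put $a_i:=a_{i,q_i}$, so that $w(a_i)+q_i\rho_i=\eta$. For $x\in B_\eta(K^t)$ put $s_i:=w(a_ix_i^{q_i})>\eta$ and $s:=\min_{i\in I}s_i$. We claim that every other term $a_{i,n}x_i^n$ has level $>s$ if $s<\eta'$, and level $\ge\eta'$ if $s\ge\eta'$. There are three cases.
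\begin{itemize}
\item If $i\notin I$, the level of $f_i$ exceeds $\eta$ and lies in $\frac1{n_0}\Z\cup\{\infty\}$. So it is at least $\eta'$.
\item If $i\in I$ and $n>q_i$, the term has level at least $\eta+n(v(x_i)-\rho_i)>s_i$.
\item If $i\in I$ and $n<q_i$, the term has level $\lambda(s_i)$, where $\lambda(y):=w(a_{i,n})+n(y-w(a_i))/q_i$. This function is increasing and $\lambda(\eta)>\eta$. Its only fixed point, $(q_iw(a_{i,n})-nw(a_i))/(q_i-n)$, lies in $\frac1M\Z$. Hence $\lambda(y)>y$ on $[\eta,\eta')$ and $\lambda(\eta')\ge\eta'$.
\end{itemize}
By (R1) and Lemma \ref{lem:aniso}, we get $w(\psi(x))=s$ if $s<\eta'$, and $w(\psi(x))\ge\eta'$ otherwise. Therefore
$$\overline B:=\{x\in B_\eta(K^t):v(x_i)\ge\rho_i'\text{ for }i\in I\}=\{x\in B_\eta(K^t):w(\psi(x))\ge\eta'\}.$$
The second description shows that $\overline B$ is a subgroup.

By Lemma \ref{lem:disc}(i), a tame map to $B_\eta$ factors through $D_{\rho'}$ if and only if it sends $K^t$-points into $\overline B$. This gives property (i) of a stage. Applied to multiplication and conjugation, it shows that $B_{\eta'}$ is a polydisc group and that $B_{\eta'}(K^t)$ is normal in $\overline B$. Applied to $z\mapsto y^{-1}(y+z)$, it shows that $y,y'\in\overline B$ have the same class in $\overline B/B_{\eta'}(K^t)$ whenever $v(y_i-y_i')>\rho_i'$ for all $i$.

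Now choose $d$ such that $d\rho_i'\in\Z$ whenever $\rho_i'\in\Z_{(p)}$. By the last observation, $I_d$ acts trivially on $\overline B/B_{\eta'}(K^t)$. This quotient has no non-trivial element of finite order prime to $p$, by Lemma \ref{lem:disc}(iii) applied to $B_\eta$ and $B_{\eta'}$. For sufficiently divisible $d$, a cocycle as in Theorem \ref{thm:eq}(ii) takes values in $B_\eta(K^t)$, hence in $\overline B$. Its image in the quotient is a continuous homomorphism from $I_d$, whose order is prime to $p$. So this image is trivial, which is property (ii).
\end{proof}

\begin{proposition}\label{prop:type}
The stage $B_{\eta'}$ has a reduced frame which either has smaller type than the given frame, or has the same exponents $q_i$ and the radii $\rho_i'$.
\end{proposition}
\begin{proof}
Restrict each $\gamma_i$ to $D_{\rho_i'}$, and reduce at level $\eta'>0$. For $i\in I$, the curve $\gamma_i$ now has positive level as a map to $B$. Its reduction $\tilde f_i$ is $\tilde a_iT^{q_i}$ plus terms of lower degree.

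Call a term of $\tilde f_j$ \emph{unwanted} if its degree is $<q_j$. Choose an unwanted term of least degree $n$, and put $I':=\{i:q_i\le n\}$. For $i\in I'$ we have $\tilde f_i=\tilde a_iT^{q_i}$, and all other $\tilde f_i$ have order $\ge n$. So Lemma \ref{lem:step} applies to $I'$ and the chosen term.

In case (b), Lemma \ref{lem:reduced} gives a reduced frame whose type starts with the $q_i$ for $i\in I'$, followed by $n$. In the old type, these $q_i$ are followed by an entry $>n$. So the type has dropped.

In case (a), we make the substitution. If $j\notin I$, it raises the order of $\tilde f_j$. If $j\in I$, then by (R3) it removes the chosen term and changes no other, and $\gamma_j$ still has positive level. We then continue with the next unwanted term. If case (b) never occurs, the curves converge $T$-adically as in Lemma \ref{lem:reduced}. The limit is a frame without unwanted terms, hence a reduced frame with the old exponents.
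\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
Choose a reduced frame of $B$ by Lemma \ref{lem:reduced}, and apply the two propositions repeatedly. The type drops only finitely often. From then on, the exponents and the radii $\rho_j$ with $j\notin I$ are constant, and hence so is $M$. Thus there are stages of arbitrarily large level.

After a linear isometry, we may write $C=D_{\sigma'}\times D_{\sigma''}$, where the first factor is tangent to the image of $\psi$. Write $\psi=(\psi',\psi'')$ accordingly. By hypothesis, $\psi'$ has a convergent local section $\varsigma$, and $\psi''=\phi\circ\psi'$ for a convergent series $\phi$ of order $\ge2$. For large $\eta$, the section $\varsigma$ is a map $D_{\sigma'+\eta}\to B$, and $\psi\varsigma=(\mathrm{id},\phi)$ has level $\ge\eta$. Choose a stage $B_\eta$ at such a level. Then $\varsigma$ factors through $B_\eta$.

So $\psi'\colon B_\eta\to D_{\sigma'+\eta}$ is a map with a section. The tangent space of $B_\eta$ is therefore the orthogonal sum of the image of $d\varsigma$ and the kernel of $d\psi'$. Let $z$ be the linear projection onto that kernel. By Lemma \ref{lem:disc}(ii), $(\psi',z)$ identifies $B_\eta$ with a product of two polydiscs. The fibre $B_\infty$ of $\psi'$ over $0$ is thus a polydisc, and it is the zero locus of $\psi$ in $B_\eta$. Both claims follow from the properties of a stage.
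\end{proof}

\section{Rationality of jumps}
Let $G$ be a smooth algebraic $K$-group of dimension $g$ with an integral structure $(L,\sM)$. Choosing parameters along the unit section identifies the formal group $\widehat\sM$ with the open unit polydisc over $L$.

\begin{theorem}\label{thm:structure}
There is a polydisc subgroup $P\subseteq G$, with radii $-j_1,\dots,-j_g$ for some $j_i\in\Q\cap[0,1)$, such that the following hold.
\begin{enumerate}[(i)]
\item A pointed formal morphism over $K(d)$ from a polydisc to $G$ is a tame map to $P$ if and only if it has level $\ge0$ in the parameters of $\widehat\sM$.
\item The formal group of $\sH(d)$ is the sub-polydisc of $P$ with radii $-\lfloor dj_i\rfloor/d$. In particular, the elementary divisors of $\Lie\sH(1)\otimes\Og_{K(d)}\subseteq\Lie\sH(d)$ are the $\lfloor dj_i\rfloor$.
\item There is a $\delta$ such that $\bH(d)\cong\bH(\gcd(d,\delta))$ for all $d$.
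\end{enumerate}
\end{theorem}
\begin{proof}
(i) Choose an orthogonal $K$-basis $(\omega_i)$ of $L$. The graded ring $\widetilde L\otimes_{\widetilde K}\widetilde K^t$ is ind-étale over $\widetilde L$, hence reduced. So the tensor product norm on $L\otimes_KK^t$ is the spectral norm:
$$\min_{\gamma\in\Gamma}v\Big(\sum_ix_i\gamma(\omega_i)\Big)=\min_i\big(v(x_i)+v(\omega_i)\big)\qquad(x_i\in K^t).$$
Expand each parameter of $\widehat\sM$ in this basis. This makes $B:=\Res_{L/K}\widehat\sM$ a polydisc group, with radii $-v(\omega_i)$, which is open in $R:=\Res_{L/K}G_L$. The group $\Gamma$ acts on $R$ and on $B$ by $K$-automorphisms, and $R^\Gamma=G$.

Let $C:=\prod_{\gamma\in\Gamma}B$, let $\alpha(x):=(\gamma x)_\gamma$, and let $\beta$ be the diagonal. Then $\psi$ is the restriction of an orbit map for the action $x\cdot(y_\gamma)=(\gamma(x)y_\gamma x^{-1})$ of $R$ on $\prod_\gamma R$. The stabiliser is the smooth group $G$, so $\psi$ is a submersion followed by an immersion. Theorem \ref{thm:eq} now gives a polydisc group $P:=B_\infty$ of dimension $g$. We scale its coordinates by powers of $\pi$ so that its radii lie in $(-1,0]$. Claim (i) follows from Theorem \ref{thm:eq}(i), the displayed formula and the Galois stability of $\sM$.

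(ii) By (MP) and (i), the formal group of $\sH(d)$ maps to $P$. Hence
$$\Lie\sH(d)\subseteq\{\xi\in K(d)^g:v(\xi_i)\ge-j_i\}=\{\xi\in K(d)^g:v(\xi_i)\ge-\lfloor dj_i\rfloor/d\}.$$
Conversely, the sub-polydisc $P_d$ in (ii) is a unit polydisc over $K(d)$ which maps to $\widehat\sM$ over $L(d)$. By (MP), it maps to the formal group of $\sH(d)$. So the inclusion above is an equality, and this last map is an isomorphism.

(iii) By (ii), $P(K^t)$ is the union over $d$ of the kernels of reduction in $H(d)$. Therefore
$$\bH(d)(k)=H(d)/(H(d)\cap P(K^t)).$$
Choose $\delta$ such that $K(\delta)\supseteq L\cap K^t$ and Theorem \ref{thm:eq}(ii) holds for $\delta$. Let $x\in H(\delta m)$. Each $\theta\in I_\delta$ extends to an $L$-automorphism of $LK^t$, which acts trivially on the residue field. So $x^{-1}\theta(x)$ reduces to the identity of $\sM$, and thus lies in $B(K^t)^\Gamma$. By Theorem \ref{thm:eq}(ii), this cocycle takes values in $P(K^t)$.

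Hence $\mu_m$ acts trivially on the $k$-points of the smooth group $\bH(\delta m)$. These points are dense, so (\ref{eq:fix}) gives $\bH(\delta m)=\bH(\delta)$. For any $d$, it follows that $\bH(d)=\bH(d\delta)^{I_d}=\bH(\delta)^{I_d}$. This depends only on the image of $I_d$ in $\Gal(K(\delta)/K)$, hence only on $\gcd(d,\delta)$.
\end{proof}

Together with Lemma \ref{lem:int} and (\ref{eq:class}), this proves parts (i) and (ii) of Theorem \ref{A}.

\section{Motivic zeta functions}
Let $Z(x)\in K_0(\mathrm{Var}_k)[\![x]\!]$ and $c\in\Q_{\ge0}$. We say that $Z(\LL^{-s})$ has a \emph{unique pole at $c$, of order $n$}, if $n\ge1$ is the least non-negative integer such that $(1-\LL^{ec}x^e)^nZ(x)$ is a polynomial for some $e\ge1$ with $ec\in\Z$.

\subsection{Group schemes}
\begin{theorem}\label{thm:zetaA}
In the situation of Theorem \ref{thm:structure}, put $c:=\sum j_i$. Let $e$ be a common multiple of $p$, $\delta$ and the denominators of the $j_i$. Then
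$$\sum_{p\nmid d}[\sH(d)_k]\LL^{\sum_i\lfloor dj_i\rfloor}x^d=\frac1{1-\LL^{ec}x^e}\sum_{1\le a\le e,\ p\nmid a}[\sH(a)_k]\LL^{\sum_i\lfloor aj_i\rfloor}x^a.$$
\end{theorem}
\begin{proof}
Replacing $d$ by $d+e$ adds $ec$ to the exponent of $\LL$. It preserves $[\sH(d)_k]$ by (\ref{eq:class}) and Theorem \ref{thm:structure}(iii).
\end{proof}

\subsection{Wound algebraic groups}\label{sec:wound}
Let $G$ be smooth, connected and wound, and either commutative or unipotent. If $\operatorname{char}K=0$, then $G$ is semiabelian. In positive characteristic we need a bound which is uniform over all tame extensions.

\begin{lemma}\label{lem:bounded}
Let $\operatorname{char}K=p$, and let $V$ be a unipotent quotient of $G$. Then $V$ has a flat affine group scheme model $\mathscr V$ of finite type over $\Og_K$ such that $G(K^t)$ maps into $\mathscr V(\Og_{K^t})$.
\end{lemma}
\begin{proof}
Extensions of $\Ga$ by a torus split, so the quotient of $G$ by its maximal torus is wound. Woundness is preserved by separable extensions \cite[Corollary B.3.5]{CGP}. We may therefore assume that $G_{K^{\mathrm{sep}}}$ contains neither $\Ga$ nor $\Gm$.

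Let $O\supseteq K$ be a strictly Henselian valuation ring whose residue field $\kappa$ is separable over $K$. We claim that $G(O)=G(\operatorname{Frac}O)$. If $G$ is commutative, then $G_{K^{\mathrm{sep}}}$ has a compactification with no rational point on the boundary \cite[10.2, Theorem 7]{BLR}. The boundary has no $\kappa$-point either, since the closure of such a point would be geometrically reduced. So the claim follows from the valuative criterion of properness. A wound unipotent group is a successive extension of commutative wound ones \cite[Corollary B.3.3]{CGP}. The claim passes to extensions, because $O$-points lift along smooth surjections.

Let $F$ be a non-principal ultrapower of $K^t$, and let $O'\subseteq F$ be the valuation ring of classes of bounded sequences. Its residue field $\kappa'$ is separable over $K$. Indeed, a finite-dimensional $K^p$-subspace of $K$ has an orthogonal basis $(b_i)$. By Lemma \ref{lem:aniso}, $v(\sum b_iy_i^p)=\min v(b_iy_i^p)$ for all $y_i\in K^t$. So the $b_i$ remain independent over $\kappa'^p$.

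Applying the claim to the strict Henselisation of $O'$, we see that no regular function on $G$ tends to infinity along a sequence in $G(K^t)$. So the image of $G(K^t)$ in $V$ is bounded. Embed $V$ into a group of unitriangular matrices, and conjugate by a diagonal matrix which makes this image integral. We may take for $\mathscr V$ the closure of $V$.
\end{proof}

Suppose that $G$ is commutative. Choose $r\ge0$ such that $G':=p^rG$ is semiabelian; we take $r=0$ in characteristic $0$. Then $V:=G/G'$ is unipotent, and $(p^r,\mathrm{can})\colon G\to G'\times V$ is an isogeny with kernel $G'[p^r]$. Let $A$ be the Abelian quotient of $G'$, and let $L/K$ be a finite Galois extension over which $G'$ has semiabelian reduction. Let $X$ be the character group of the toric part of the reduction of $A_L$, with its action of $\Gal(L/K)$. We define
$$\tau(d):=\operatorname{rank}X^{\Gal(K^{\mathrm{sep}}/K(d))}.$$
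For unipotent $G$ we put $\tau(d):=0$.

\begin{theorem}\label{thm:zetaB}
The jumps $j_i$ of $G$ lie in $\Q\cap[0,1)$, and its $d$-jumps are the $\lfloor dj_i\rfloor$. There is a $\delta$ such that, for all $d$ and with $d_0:=\gcd(d,\delta)$,
\begin{equation}\label{eq:growth}
[\sG(d)_k^{\mathrm{qc}}]=(d/d_0)^{\tau(d_0)}\,[\sG(d_0)_k^{\mathrm{qc}}].
\end{equation}
The series $Z_G(x)$ is rational, and $Z_G(\LL^{-s})$ has a unique pole at $c_{\mathrm{tame}}(G)$, of order $1+\max_d\tau(d)$.
\end{theorem}
\begin{proof}
If $G$ is unipotent, Lemmas \ref{lem:bounded} and \ref{lem:int} give an integral structure with $H(d)=G(K(d))$ for all $d$. Then $\sH(d)$ is the Néron model \cite[7.1, Theorem 1]{BLR}, so the first two claims follow from Theorem \ref{thm: structure}. We now prove them for commutative $G$. Let $\Phi(d)$ be the component group of $\sG(d)_k$, so that $[\sG(d)_k^{\mathrm{qc}}]=\#\Phi(d)_{\mathrm{tors}}\cdot[\sG(d)_k^0]$.

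\emph{Identity components.} Let $\sG'$ be the semiabelian model of $G'_L$. Apply Lemma \ref{lem:int} to $\sG'\times\mathscr V_{\Og_L}$, enlarging $L$. This gives an integral structure on $G$ with
$$H(d)=\{x\in G(K(d)):p^rx\in\sG'(\Og_{L(d)})\}.$$
Let $\Phi'(d)$ be the component group of $G'$ over $L(d)$. Then $H(d)$ is the group of points of the open subgroup scheme $\sG(d)^\natural\subseteq\sG(d)$ defined by the kernel of $p^r\colon\Phi(d)\to\Phi'(d)$.

Over $\Og_{L(d)}$, the scheme $\sG(d)^\natural$ maps to $\sG'$ by the Néron property. It also maps to $\mathscr V$. Indeed, $k$-points are dense in its special fibre, so a function on its generic fibre which is integral on all sections is regular. By normality, it maps to $\sM$. Now (MP) and the Néron property give $\sG(d)^\natural=\sH(d)$. Theorem \ref{thm:structure} yields the claim on jumps. With (\ref{eq:class}), it also shows that $[\sG(d)_k^0]=[\sG(d_0)_k^0]$, and that the kernel of $\Phi(d)\to\Phi'(d)$ has bounded order.

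\emph{The $p$-part.} The torus of $G'$ splits over $L$, so $\Phi'(d)_{\mathrm{tors}}$ injects into the component group of $A_{L(d)}$. The order of the latter is $[L(d):L]^{\operatorname{rank}X}$ times a constant \cite[IX, 11.5]{SGA7}. Hence the order of $\Phi(d)[p^\infty]$ is bounded.

Restriction and trace give maps between $\Phi(d)$ and $\Phi(dm)$; the trace respects identity components by \cite[Proposition A.5.9]{CGP}. The two composites are multiplication by $m$ and $\sum_{\zeta\in\mu_m}\zeta$. Thus $\Phi(d)[p^\infty]=\Phi(dm)[p^\infty]^{\mu_m}$. Replace $\delta$ by a multiple for which $\Phi(\delta)[p^\infty]$ has maximal order. As at the end of the proof of Theorem \ref{thm:structure}, we obtain $\Phi(d)[p^\infty]\cong\Phi(d_0)[p^\infty]$.

\emph{The prime-to-$p$ part} (cf.\ \cite{HNComp}). We may assume that $K(\delta)\supseteq L\cap K^t$. For a prime $\ell\ne p$, let $\Lambda$ be the module of invariants of wild inertia in $T_\ell G=T_\ell G'$. Let $\theta$ be a topological generator of $I_{d_0}$, and put $m:=d/d_0$. The group $\sG(d)^0(\Og_{K(d)})$ is $\ell$-divisible, so $\Phi(d)[\ell^\infty]$ is the quotient of $G(K(d))[\ell^\infty]$ by its maximal divisible subgroup. In other words,
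$$\Phi(d)[\ell^\infty]\cong\big(\Lambda/(\theta^m-1)\Lambda\big)_{\mathrm{tors}}.$$

By Grothendieck's orthogonality theorem \cite[IX, 2.4 and 3.5]{SGA7}, the quotient of $V_\ell G'$ by its $\Gal(K^{\mathrm{sep}}/L)$-invariants is isomorphic to $X\otimes\Q_\ell$. So the eigenvalues of $\theta$ on $\Lambda$ have order dividing $\delta/d_0$, which is prime to $m$. Moreover, $1$ has multiplicity $\tau(d_0)$ as an eigenvalue on $(\theta-1)\Lambda$. For every other eigenvalue $\zeta$, the number $(\zeta^m-1)/(\zeta-1)$ is a unit. Hence $1+\theta+\dots+\theta^{m-1}$ has determinant $m^{\tau(d_0)}$ times a unit on $(\theta-1)\Lambda$. It follows that $\#\Phi(d)[\ell^\infty]/\#\Phi(d_0)[\ell^\infty]$ is the $\ell$-part of $m^{\tau(d_0)}$. This proves (\ref{eq:growth}).

\emph{The pole.} Take $c$ and $e$ as in Theorem \ref{thm:zetaA}, and put $y:=\LL^{ec}x^e$. Let $1\le a\le e$ be prime to $p$, and put $a_0:=\gcd(a,\delta)$. The terms of $Z_G(x)$ with $d\equiv a\bmod e$ add up to
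$$[\sG(a_0)_k^{\mathrm{qc}}]\,\LL^{\ord_G(a)}x^a\sum_{n\ge0}\Big(\frac{a+ne}{a_0}\Big)^{\tau(a_0)}y^n.$$
The last sum lies in $(1-y)^{-\tau(a_0)-1}\Z[y]$. This gives rationality and the upper bound for the order.

For the lower bound, evaluate the Poincaré polynomial \cite{NS} at a large real number $u$. This sends $\LL$ to $u^2$, and the finitely many classes $[\sG(a_0)_k^{\mathrm{qc}}]$ to positive numbers. The coefficient of $x^d$ becomes comparable to $d^{\tau(d)}u^{2cd}$. A denominator $(1-\LL^{e'c}x^{e'})^n$ would make it $O(d^{n-1}u^{2cd})$. As $\tau(d)$ is maximal whenever $\delta\mid d$, we get $n\ge1+\max_d\tau(d)$.
\end{proof}

\begin{remark}
The formula for the $d$-jumps shows that the step of index $a$ of Edixhoven's filtration has dimension $\#\{i:j_i\ge a\}$. So this dimension is left-continuous in $a$, and $1$ is never a jump. Both points were left open in \cite[Remark 2.2]{OV}.
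\end{remark}

\section{Jumps of tori in the case of imperfect residue field}
Let $T$ be a torus split by $L$. We give it the integral structure defined by the split torus over $\Og_L$, and write $P_T$ for the polydisc of Theorem \ref{thm:structure}. It is functorial in $T$, and the jumps of $T$ are the negatives of its radii modulo $\Z$.

\begin{remark}
Theorem \ref{thm:structure}(i) describes the jumps in terms of the character lattice. The level of $\xi\in\Lie T=\Hom_\Gamma(X^*(T),L)$ in $P_T$ is the largest $r$ such that $\xi$ is the linear term of an equivariant homomorphism from $X^*(T)$ to the group
$$\Big\{1+\sum_{n\ge1}c_nz^n:\ c_n\in L,\ v(c_n)\ge nr\Big\}.$$
The jumps are the levels, modulo $\Z$, of an orthogonal basis. This is a version with fractional radii of de Shalit's description of the Lie algebra of the Néron model \cite[Appendix]{CY}.
\end{remark}

\subsection{A family of tori}
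Let $\Xi$ be a finite Abelian group of order prime to $p$, written additively. Let $\Sigma\subseteq\Xi$ be non-empty with $p\Sigma=\Sigma$, and let $b\colon\Xi\to\Z$ be a function. For $\boldsymbol\nu=(\nu_1,\dots,\nu_i)\in\Xi^i$, put $|\boldsymbol\nu|:=\sum\nu_h$ and $b(\boldsymbol\nu):=\sum b(\nu_h)$. Given $s\colon\Sigma\to\mathbf R$, define for $1\le i\le p-1$ and $\xi\in\Xi$
\begin{equation}\label{eq:s}
s_i(\xi):=\max\big\{b(\boldsymbol\nu)+s(p\chi)/p\ :\ \chi\in\Sigma,\ \boldsymbol\nu\in\Xi^i,\ \chi+|\boldsymbol\nu|=\xi\big\}.
\end{equation}
The operator $s\mapsto s_{p-1}|_\Sigma$ is a contraction. From now on, $s$ denotes its unique fixed point. It solves an invertible linear system over $\Q$, so its values are rational.

Let $k$ be a separable closure of the rational function field $\overline\F_p(a_\nu:\nu\in\Xi)$, and put $K:=k(\!(\pi)\!)$.

\begin{proposition}\label{prop:torus}
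There is a $K$-torus, split by an elementary Abelian $p$-extension of ramification index one, such that $-s(\chi)/p$ is congruent modulo $\Z$ to a jump for every $\chi\in\Sigma$.
\end{proposition}
\begin{proof}
Replace $b$ by $b+N$ for a large integer $N$. This adds $pN$ to $s$ and $(i+1)N$ to $s_i$, so it does not change the claim. Below, $O(1)$ denotes a quantity bounded independently of $N$ and of the point considered.

\emph{The extension.} Let $S:=\Hom(\Xi,\overline\F_p^\times)$, and regard the elements of $\Xi$ as functions on $S$. For $e\in S$, put
$$c_e:=\sum_{\nu\in\Xi}\nu(e)^pa_\nu\pi^{-pb(\nu)},\qquad L_e:=K(z_e),\qquad z_e^p-z_e=c_e.$$
Then $v(z_e)=-\max b=-N+O(1)$. Let $L$ be the compositum of the $L_e$. By Fourier inversion,
$$\Big(\pi^{b(\nu)}|S|^{-1}\sum_e\nu(e)^{-1}z_e\Big)^p-a_\nu$$
has valuation at least $(p-1)N-O(1)>0$. So the residue field of $L$ contains all $a_\nu^{1/p}$, and the residue degree is at least $p^{|S|}\ge[L:K]$. Hence $L/K$ has ramification index one. Likewise, $1,z_e,\dots,z_e^{p-1}$ are orthogonal over $K^t$.

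\emph{The torus.} Put $T_e:=(\Res_{L_e/K}\Gm)/\Gm$. The norm-one torus $T_e^1$ is the $\mu_p$-torsor over $T_e$ of $p$-th roots of the norm. The span of $\Sigma$ in $\overline\F_p^S$ is stable under Frobenius, so it comes from a subspace $\mathcal C\subseteq\F_p^S$. Let $T$ be the quotient of $\prod_eT_e^1$ by the annihilator of $\mathcal C$ in $\mu_p^S$. This is a torus split by $L$.

Near the identity, represent points of $T_e$ by $1+y_e$ with $y_e=\sum_{i=1}^{p-1}u_{e,i}z_e^i$. Let $n_e$ be the norm of $1+y_e$. Over this chart, $T$ is defined by the equations
\begin{equation}\label{eq:T}
W_\lambda^p=\prod_en_e^{\lambda_e},
\end{equation}
where $\lambda$ runs through a basis of $\mathcal C$, lifted to $\{0,\dots,p-1\}^S$.

The identity component of the Néron model of $T_e(d)$ is $(\Res_{\Og_{L_e(d)}/\Og_{K(d)}}\Gm)/\Gm$ (see \cite[Proposition 2.4]{OV}). So $P_{T_e}$ is the polydisc $v(y_e)>0$. In particular, the $u_{e,i}$, and then the $W_\lambda$, are bounded power series on $P_T$.

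\emph{A first estimate.} Consider a $K^t$-point of $\prod_eP_{T_e}$, and put $m:=\min_ev(y_e)>0$. The trace of $\sum_{i<p}x_iz_e^i$ is $-x_{p-1}$, so the trace raises valuations by at least $(p-1)N-O(1)$. Expand the product of the conjugates of $1+y_e$, and group the mixed terms into traces. This gives
\begin{equation}\label{eq:norm}
n_e=1+\sum_ic_e^iu_{e,i}^p-u_{e,p-1}+E_e,\qquad v(E_e)\ge2m+(p-1)N-O(1).
\end{equation}
Here $E_e$ is a polynomial of order $\ge2$ in the $u_{e,i}$. Note also that $v(u_{e,p-1})\ge m+(p-1)N-O(1)$.

Now suppose that the point comes from $P_T(K^t)$. The derivation
$$\partial_e:=c_e|S|^{-1}\sum_\nu\nu(e)^{-p}\pi^{pb(\nu)}\frac{\partial}{\partial a_\nu}$$
of $K^t$ lowers valuations by at most $O(1)$. It fixes $c_e$ and kills $c_{e'}$ for $e'\ne e$. Choose $\lambda$ with $\lambda_e\ne0$, and take the logarithmic derivative of (\ref{eq:T}). We obtain
$$p\,v(y_e)=v\Big(\sum_ii\,c_e^iu_{e,i}^p\Big)\ge m+(p-1)N-O(1).$$
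This holds for every $e$, so $m\ge N-O(1)$.

\emph{Fourier coordinates.} Put $U_{i,\xi}:=\sum_e\xi(e)u_{e,i}$ for $\xi\in\Xi$. For $\chi\in\Sigma$, write $\chi=\sum_\lambda\kappa_\lambda\lambda$ as a function on $S$, and put $w_\chi:=\sum_\lambda\kappa_\lambda(W_\lambda-1)$. These are invertible linear changes of coordinates over $\overline\F_p$. By (\ref{eq:norm}), the system (\ref{eq:T}) becomes
\begin{equation}\label{eq:fourier}
U_{p-1,p\chi}=-w_\chi^p+\sum_{i=1}^{p-1}\sum_{\boldsymbol\nu\in\Xi^i}a_{\nu_1}\cdots a_{\nu_i}\big(\pi^{-b(\boldsymbol\nu)}U_{i,\chi+|\boldsymbol\nu|}\big)^p+E_\chi\qquad(\chi\in\Sigma).
\end{equation}
Here $E_\chi$ is a polynomial of order $\ge2$ in the $U_{i,\xi}$. Whenever $m\ge N-O(1)$, we have $v(E_\chi)\ge(p+1)N-O(1)>s(p\chi)$.

The monomials of degree $<p$ in the $a_\nu$ are linearly independent over $k^p$, and each occurs in (\ref{eq:fourier}) with a multiplicity prime to $p$. Hence the right-hand side without $E_\chi$ has valuation
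\begin{equation}\label{eq:min}
p\cdot\min\big\{v(w_\chi),\ v(U_{i,\chi+|\boldsymbol\nu|})-b(\boldsymbol\nu)\big\},
\end{equation}
where the minimum runs over all $i$ and $\boldsymbol\nu$.

\emph{The radii.} Let $D$ be the polydisc in which $U_{i,\xi}$ has radius $s_i(\xi)$ and $w_\chi$ has radius $s(p\chi)/p$. For a point of $P_T(K^t)$, let $\Delta\ge0$ be minimal such that $v(U_{p-1,\chi})\ge s(\chi)-\Delta$ for all $\chi\in\Sigma$. By (\ref{eq:fourier}), (\ref{eq:min}) and (\ref{eq:s}),
$$v(w_\chi)\ge(s(p\chi)-\Delta)/p\qquad\text{and}\qquad v(U_{i,\xi})\ge s_i(\xi)-\Delta/p.$$
Since $s_{p-1}=s$ on $\Sigma$, this forces $\Delta=0$. By Lemma \ref{lem:disc}(i), $P_T$ maps to $D$.

Conversely, $m\ge N-O(1)$ on $D$. So the right-hand side of (\ref{eq:fourier}) is a map from $D$ to the disc of radius $s(p\chi)$, without linear terms. By Lemma \ref{lem:disc}(ii), we can solve for the $U_{p-1,\chi}$ with $\chi\in\Sigma$. Thus $T\cap D$ is a polydisc, whose coordinates are the $w_\chi$ and the remaining $U_{i,\xi}$. It maps to $\prod_eP_{T_e}$, and the $p$-th power of every character of $T$ is a character of $\prod_eT_e$. So it maps to $P_T$ by Theorem \ref{thm:structure}(i). Therefore $P_T=T\cap D$, and the $s(p\chi)/p$ are among its radii.
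\end{proof}

\subsection{Prescribing a jump}
\begin{theorem}\label{thm:tori}
Every $j\in\Q\cap[0,1)$ is a jump of one of the tori of Proposition \ref{prop:torus}.
\end{theorem}
\begin{proof}
We must find $\Xi$, $\Sigma$ and $b$ such that $s(\chi)/p\equiv-j\bmod\Z$ for some $\chi\in\Sigma$. Put $x_h:=-p^hj/(p-1)$ for $h\ge0$. This sequence is eventually periodic modulo $\Z$, so there are $n_0$ and $n\ge n_0+3$ with $x_n\equiv x_{n_0}$. For $0\le h<n$, let $h^+:=h+1$, except that $(n-1)^+:=n_0$. The numbers $\beta_h:=px_h-x_{h^+}$ are integers. Put $\beta:=\max|\beta_h|$, and choose an integer $M>2p\beta$.

Let $\ell>p^2$ be a prime, and let $\Xi$ be the $\F_\ell$-vector space with basis $\epsilon_0,\dots,\epsilon_{n-1}$. Let $\Sigma$ be the set of non-zero multiples of basis vectors. Call the elements
$$\nu_h:=(p-1)^{-1}(\epsilon_h-p^{-1}\epsilon_{h^+})$$
\emph{special}. Put $b(\nu_h):=M+\beta_h$, and $b:=0$ elsewhere. Taking $\chi=p^{-1}\epsilon_{h^+}$ and $\boldsymbol\nu=(\nu_h,\dots,\nu_h)$ in (\ref{eq:s}) gives
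\begin{equation}\label{eq:rec}
s(\epsilon_h)\ge(p-1)(M+\beta_h)+s(\epsilon_{h^+})/p.
\end{equation}
We claim that equality holds.

From (\ref{eq:rec}) we get $s(\epsilon_h)\ge p(M-\beta)$, and from (\ref{eq:s}) we get $s\le p(M+\beta)$ everywhere. So a tuple with a non-special entry contributes at most $(p-1)(M+\beta)<p(M-\beta)$ to the maximum defining $s(\epsilon_h)$. This maximum is therefore attained at a tuple $\boldsymbol\nu$ of special elements, say with $\nu_i$ occurring $m_i$ times. Then
$$p(p-1)|\boldsymbol\nu|=\sum_im_i(p\epsilon_i-\epsilon_{i^+}),\qquad\sum_im_i=p-1.$$
If $m_i>0$, the coefficients of $\epsilon_i$ and $\epsilon_{i^+}$ in this sum are non-zero integers of absolute value $<\ell$. The sets $\{i,i^+\}$ have two elements and are pairwise distinct, whereas $|\boldsymbol\nu|=\epsilon_h-\chi$ has at most two non-zero coordinates. So only one $i$ occurs, and $\epsilon_h-\chi=\epsilon_i-p^{-1}\epsilon_{i^+}$. As $-p^{-1}\ne1$ in $\F_\ell$, we get $i=h$. This proves the claim.

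With equality, the system (\ref{eq:rec}) has the unique solution $s(\epsilon_h)/p=M+(p-1)x_h$. In particular, $s(\epsilon_0)/p=M-j$.
\end{proof}

\end{document}
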